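# The sum-of-squares value of random regular CSPs at every constant degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Musipatla, O'Donnell, Schramm and Wu identified the limiting value of the basic SDP, that is, of degree-2 sum-of-squares (SoS), on sparse random 2CSPs. We identify the limiting SoS value at every constant degree for isotropic models. These include Max-Cut on random regular graphs and both running examples of their paper. The lower bound is an Alon–Boppana theorem for SoS: every instance of large girth has SoS value almost as large as that of any Ramanujan instance. This proves the Max-Cut and independent-set certification conjectures of Kunisky and Yu for constant-degree SoS. For arbitrary matrix polynomials, we extend the original theorem to the SDP strengthened by all valid inequalities on $t$ variables.

## 1. Introduction

### 1.1 Previous results

A *functional of degree $2k$* on $\{\pm1\}^U$ is a linear map $\tilde{\mathbb E}$ on multilinear polynomials of degree at most $2k$, with $\tilde{\mathbb E}1=1$. It is a *pseudo-expectation* if $\tilde{\mathbb E}g^2\ge0$ whenever $\deg g\le k$; in that case $|\tilde{\mathbb E}x^S|\le1$. Write $\mathrm{SoS}_{2k}(f)$ for the maximum of $\tilde{\mathbb E}f$ over pseudo-expectations.

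- **Degree 2.** Musipatla, O'Donnell, Schramm and Wu [MOSW] determined the limiting SDP value of random signed lifts of any matrix polynomial, extending [MS, DMOSS, MOP]. For Max-Cut on random $d$-regular graphs the limit is $\frac12+\frac{\sqrt{d-1}}d$ [MS].
- **Degree 4.** For Max-Cut, Mohanty, Raghavendra and Xu [MRX] proved the lower bound $\frac12+\frac{\sqrt{d-1}}d(1-\varepsilon-O_\varepsilon(d^{-1/2}))$.
- **Higher degree.** Tight bounds are known for predicates supporting a pairwise independent distribution [KMOW], which excludes Max-Cut. For independent set, there are lower bounds on Erdős–Rényi graphs [KPX] and on regular graphs of growing degree [Xu]; these do not determine the limit. In August 2026, Yu [Yu] listed higher-degree lower bounds on constant-degree random regular graphs as open.
- **Conjectured bounds.** Let $\gamma_d^{\rm MC}$ and $\gamma_d^{\rm IS}$ be the suprema of the cut fraction and the independence ratio over $d$-regular Ramanujan multigraphs. Following [BBKMW], Kunisky and Yu [KY] conjectured that no efficient algorithm certifies better bounds on random $d$-regular graphs; see [NRT] for this formulation. They proved lower bounds for local-statistics programs of degree 2 in the assignment variables.

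To my knowledge, even convergence of the degree-4 Max-Cut value was unknown.

### 1.2 Isotropic models

Let $T$ be the $(d_1,d_2)$-biregular tree, with a base edge $e_0$. Assume
$$q:=\sqrt{(d_1-1)(d_2-1)}>1.$$
All automorphisms and covering maps preserve the two sides.

An *isotropic model* consists of a sign group $\Sigma=\{1\}$ or $\{\pm1\}$, and a real polynomial $h$ in finitely many of the bits $x_v\in\{\pm1\}^r$, $v\in V(T)$. An *instance* is a finite $(d_1,d_2)$-biregular bipartite multigraph $G$ with edge signs in $\Sigma$.

Let $\tilde G$ be the cover of $G$ on $V(G)\times\Sigma$ defined by the signs. Extend assignments to $\tilde G$ by $x_{(v,\sigma)}=\sigma x_v$. The objective is
$$h_G(x)=\mathbb E_\phi\,h(x\circ\phi),$$
where $\phi:T\to\tilde G$ is a uniformly random covering map.

A $d$-regular graph is treated by subdividing its edges, so that $(d_1,d_2)=(d,2)$. Max-Cut is then $h=(1-x_ux_v)/2$, where $u,v$ are the neighbours of a degree-2 vertex. Regular NAE-3SAT is a signed model with $d_2=3$.

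A sequence $G_n$ is *tree-like* if, for each $\rho$, all but an $o(1)$ fraction of its balls of radius $\rho$ are acyclic.

For functions on edges, let $P_i$ average over the other $d_i-1$ edges at the side-$i$ endpoint. Writing spr for spectral radius, put
$$\mathrm{ks}(G)=q\cdot\mathrm{spr}\big(P_1P_2\text{ on mean-zero functions on }E(\tilde G)\big).$$
For an unsigned $d$-regular graph, $(d-1)P_1P_2$ is the non-backtracking matrix. By the Ihara–Bass formula, $\mathrm{ks}(G)\le1$ exactly when $G$ is Ramanujan, meaning that all eigenvalues but the top one lie in $[-2\sqrt{d-1},2\sqrt{d-1}]$.

The limiting values are described by two kinds of objects on $T$.

**Processes.** A *process* $\mu$ is a law on $(\{\pm1\}^m)^{V(T)}$ invariant under $\mathrm{Aut}(T)$ and $\Sigma$. A function of finitely many bits is *symmetric* if the stabiliser of $e_0$ fixes it. Let $\mathcal H_\mu$ be the $L^2(\mu)$-closure of the mean-zero symmetric functions.

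A symmetric $f$ has a translate $f^e$ to each edge $e$. So any noncommutative polynomial $F$ in $P_1,P_2$ acts by $Ff=\sum_eF(e_0,e)f^e$, and the $P_i$ are self-adjoint contractions of $\mathcal H_\mu$. Call $\mu$ *Ramanujan* if
$$\|F\|_{\mathcal H_\mu}\le\|F\|_{\ell^2(E(T))}\quad\text{for every }F.$$

**Chains.** A *chain* $\nu$ has a finite set of edge states with a fully supported law $\pi$. For each side it has a *star law* for $(z_v,(\omega_e)_{e\ni v})$, where $z_v\in\{\pm1\}^m$. This law is exchangeable in the edges, and each $\omega_e$ has law $\pi$.

Sample $\omega_{e_0}\sim\pi$. Then sample the stars outward, each conditionally on its one known edge state. We require the output $z$ to be $\Sigma$-invariant, so that it is a process.

For distinct edges $e,e'$ at a side-$i$ vertex, let $\hat P_ig=\mathbb E[g(\omega_{e'})\mid\omega_e]$. The chain is *subcritical* if it is below the Kesten–Stigum bound:
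$$q\cdot\mathrm{spr}(\hat P_1\hat P_2\text{ on }L^2_0(\pi))<1.$$

A *decoder* is a $\Sigma$-equivariant map $y:\{\pm1\}^m\to\{\pm1\}^r$. Regard its table as a list of Boolean variables, $r$ for each $\Sigma$-orbit. For $2k\ge\deg h$, define
$$h_\nu(y)=\mathbb E_{z\sim\nu}\,h(y\circ z),\qquad s_k=\sup_{\nu\text{ subcritical}}\mathrm{SoS}_{2k}(h_\nu).$$
The supremum runs over all $m$. The constant $s_k$ depends only on $k$ and the model.

### 1.3 New results

**Theorem 1.** Fix an isotropic model and $2k\ge\deg h$.

**(a)** Every tree-like sequence satisfies $\liminf\mathrm{SoS}_{2k}(h_{G_n})\ge s_k$.

**(b)** Every instance satisfies $\mathrm{SoS}_{2k}(h_G)\le s_k+C(\mathrm{ks}(G)-1)_+$, where $C$ depends only on the model.

**(c)** If $G_n$ is tree-like and $\limsup\mathrm{ks}(G_n)\le1$, then $\mathrm{SoS}_{2k}(h_{G_n})\to s_k$. The convergence holds in probability for:

- uniformly random $d$-regular graphs;
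- unions of $d$ random perfect matchings, with uniform signs from $\Sigma$;
- random lifts, with uniform signs from $\Sigma$, of any fixed unsigned base graph with $\mathrm{ks}\le1$.

**(d)** As $k\to\infty$, $s_k$ decreases to
$$s_\infty=\max_{\mu\text{ Ramanujan}}\mathbb E_\mu h=\sup_{\nu\text{ subcritical}}\max_y h_\nu(y).$$

Part (c) covers the running examples $p_3$ and $p_{333}$ of [MOSW]. The latter is a lift of $K_{3,3}$, which has $\mathrm{ks}=1$. For these examples, their theorem is the case $k=1$.

**Corollary 2.** Let $d\ge3$ and $k$ be fixed.

1. For Max-Cut, $s_k$ is the supremum of the degree-$2k$ SoS value over $d$-regular Ramanujan graphs, and $s_k\ge\gamma_d^{\rm MC}$. The degree-$2k$ relaxation of the independence ratio of a random $d$-regular graph has value at least $\gamma_d^{\rm IS}-o(1)$ with high probability.
2. For Max-Cut,
$$\frac12+\frac{\sqrt{d-1}-2}{d}\le s_\infty\le s_1=\frac12+\frac{\sqrt{d-1}}d.$$
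Moreover, $s_\infty=s_1$ **if and only if $d-1$ is an odd square**.
3. Random 12-regular NAE-3SAT has degree-$2k$ SoS value at least $1-o(1)$ with high probability.

By the graphs in [KY, NRT], constant-degree SoS therefore cannot certify a cut bound below $17/18$ for $d=3$, or below $113/124$ for $d=4$. The true values are at most $0.925$ and $0.869$ (see [KY]). Random regular NAE-3SAT is unsatisfiable once each variable lies in 8 clauses [DMOSS].

The next theorem concerns every model of [MOSW]. Let $p=\sum_wa_ww$ be a self-adjoint matrix polynomial with real $r\times r$ coefficients. Let $\Gamma$ be its group of reduced words, and let $A_n=p(\mathcal L_n)$ be a random signed lift. On the variables $\Gamma\times[r]$, put $h_p=\frac1r\sum_wx_w^\top a_wx_1$.

Call a pseudo-expectation on these variables *admissible* if it is invariant under right translations and the global sign change, and its cumulants vanish on all sets of sufficiently large diameter.

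Call a degree-2 pseudo-expectation *$t$-consistent* if its second moments on any $t$ variables are those of a true distribution. Let $\mathrm{SDP}_t(A_n)$ be the maximum of $\tilde{\mathbb E}[x^\top A_nx]/(nr)$ over these. Thus $t=2$ is the basic SDP, and $t=3$ adds the triangle inequalities.

**Theorem 3.** For every $p$:

**(a)** For each $t\ge2$, $\mathrm{SDP}_t(A_n)$ converges in probability to the supremum of $\tilde{\mathbb E}h_p$ over admissible $t$-consistent pseudo-expectations.

**(b)** Every admissible pseudo-expectation of degree $2k$ gives $\mathrm{SoS}_{2k}(x^\top A_nx/(nr))\ge\tilde{\mathbb E}h_p-o(1)$ with high probability.

The theorem of [MOSW] is the case $t=2$ of (a).

**Scope.** The SoS degree is constant throughout, and no rate of convergence is claimed. For non-isotropic $p$ and $k\ge2$, I do not prove an upper bound matching Theorem 3(b).

**Ideas used.** Planting Ramanujan graphs comes from [BBKMW, KY]. Truncating a planted law is a form of pseudocalibration [BHKKMP]. The certificates in Theorem 1(d) develop those of [BMR, NRT], and Ramanujan processes are a variant of the Ramanujan graphings of [BSV]. The cluster decomposition in Section 3 is modelled on localisation for many-body Schrödinger operators. The main new tool is Theorem 8.

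## 2. Cumulant matrices

Let $U$ be a finite metric space, with infinite distances allowed, whose balls of radius $t$ have at most $\Delta^{t+1}$ points. No constant below depends on $|U|$.

The cumulants of a degree-$2k$ functional are defined on tuples of length at most $2k$ by
$$\tilde{\mathbb E}[x_{u_1}\cdots x_{u_j}]=\sum_{\mathcal P\text{ partition of }[j]}\ \prod_{I\in\mathcal P}\kappa((u_i)_{i\in I}).$$
Their values on sets (tuples without repeats) may be prescribed freely, and they determine the functional. The functional is *$R$-dependent* if $\kappa(S)=0$ for all sets $S$ of diameter greater than $R$. Put
$$|\kappa|=\max_u\Big(\sum_{S\ni u}\kappa(S)^2\Big)^{1/2}.$$

Matrices are indexed by subsets of $U$ of size at most $k$. Define
$$(X\odot Y)(A,B)=\sum_{A=A_1\sqcup A_2,\ B=B_1\sqcup B_2}X(A_1,B_1)\,Y(A_2,B_2).$$
This product is commutative and associative, with unit $\mathbf 1=e_\emptyset e_\emptyset^\top$. It equals $J^\top(X\otimes Y)J$, where $Je_A=\sum_{A=A_1\sqcup A_2} e_{A_1}\otimes e_{A_2}$. So it preserves positive semidefiniteness, and $\|X\odot Y\|\le2^k\|X\|\|Y\|$.

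If $X(\emptyset,\emptyset)=0$, let $\operatorname{Exp}X=\sum_{j\le2k}X^{\odot j}/j!$. Then $\operatorname{Exp}(X+Y)=\operatorname{Exp}X\odot\operatorname{Exp}Y$. Also, Exp is bounded and Lipschitz on sets bounded in operator norm.

For nonempty $A,B$, let $K(A,B)$ be the cumulant of the concatenation of $A$ and $B$. Set the other entries of $K$ to zero. Write $K=K^\circ+K^\bullet$ for its parts on disjoint and on intersecting pairs. Put
$$M=\operatorname{Exp}K.$$

**Lemma 4.** The functional is a pseudo-expectation if and only if $M\succeq0$. In that case, for $0<\theta<1$, the noisy functional $x^S\mapsto\theta^{|S|}\tilde{\mathbb E}x^S$ has cumulants $\theta^{|S|}\kappa(S)$ and satisfies $M_\theta\succeq(1-\theta^2)^kI$.

*Proof.* Let $N(A,B)=\tilde{\mathbb E}[x^Ax^B]$. Let $K_0(A,\emptyset)=\kappa(A)$ for $A\neq\emptyset$, with all other entries zero. The definition of cumulants says $N=\operatorname{Exp}(K+K_0+K_0^\top)$. Therefore $M=WNW^\top$, where $W(A,A')=\operatorname{Exp}(-K_0)(A\setminus A',\emptyset)$ for $A'\subseteq A$ and $W(A,A')=0$ otherwise. This $W$ is unitriangular, which proves the first claim.

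Let $\Theta=\operatorname{diag}(\theta^{|A|})$ and $Y=\operatorname{diag}((1-\theta^2)^{|A|})$. The binomial theorem on $A\cap B$ gives $N_\theta=(\Theta N\Theta)\odot Y$. The map $X\mapsto\Theta X\Theta$ respects $\odot$, so $M_\theta=(\Theta M\Theta)\odot Y$. Since $M\succeq0$ and $Me_\emptyset=e_\emptyset$, we have $\Theta M\Theta\succeq\mathbf 1$. Hence $M_\theta\succeq Y$. ∎

**Lemma 5.** If $X$ is supported on pairs of nonempty sets at distance at most $D$, then
$$\|X\|\le C(k,\Delta,D)\max_u\Big(\sum_{A\ni u,\,B}X(A,B)^2\Big)^{1/2}.$$

*Proof.* Assign each nonzero entry $(A,B)$ to a point $u\in A$ within distance $D$ of $B$. This writes $X=\sum_uX_u$. Each row occurs in at most $k$ of the $X_u$, and each column in at most $k\Delta^{D+1}$. Bound $\|X_u\|$ by its Frobenius norm and apply Cauchy–Schwarz to $\sum_u\langle f,X_ug\rangle$. ∎

**Lemma 6.** Suppose $|\kappa|,|\kappa'|\le b$.

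1. With $C=C(k,\Delta,b)$, we have $\|K^\bullet\|\le C$ and $\|K^\bullet-K'^\bullet\|\le C|\kappa-\kappa'|$.
2. Suppose $\kappa$ is $R$-dependent. Then $\|K\|\le C(k,\Delta,b,R)$. If $A\cup B=S\sqcup S'$ with $\operatorname{dist}(S,S')>R$, then
$$M(A,B)=M(A\cap S,B\cap S)\,M(A\cap S',B\cap S').\tag{1}$$

*Proof.* The cumulant of a tuple with underlying set $S$ is a polynomial in the cumulants of subsets of $S$. This polynomial depends only on the pattern of repeats.

In each of its monomials $\prod_i\kappa(S_i)$, the sets $S_i$ form a connected hypergraph on $S$. To see this, split $S$ into two nonempty parts and set all cumulants of crossing sets to zero. The functional on $S$ then factorises, so the mixed cumulant vanishes identically. Hence every monomial contains a crossing set.

Now fix one point of $S$ and sum the square of a monomial over the other points. Order the $S_i$ so that each meets the fixed point or an earlier set, and sum in reverse order. The result is at most $C\prod_i|\kappa|^2$. The same estimate holds when different factors use different cumulant functions. Lemma 5 with $D=0$, together with telescoping, proves part 1.

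For part 2, Lemma 5 with $D=R$ bounds $K^\circ$. By connectedness, a tuple that splits into two nonempty parts at distance greater than $R$ has cumulant zero. This gives (1). ∎

The next lemma says that a matrix with small rows can be added to $K$ almost freely, even if its operator norm is large.

**Lemma 7.** Let $|\kappa|\le b$. Let $\Psi$ be symmetric, supported on pairs of nonempty sets each of diameter at most $D$, with all row $\ell^2$-norms at most $\eta\le1$. Then some functional has
$$|\hat\kappa-\kappa|\le C\eta,\qquad\|\hat K-K-\Psi\|\le C\eta,$$
where $C=C(k,\Delta,b,D)$.

*Proof.* On sets, define
$$\hat\kappa(S)=\kappa(S)+\tfrac12\sum_{A\sqcup B=S}\Psi(A,B).$$
Only boundedly many sets of diameter at most $D$ contain a given point. This gives the first bound, and Lemma 6 then controls $\hat K^\bullet-K^\bullet$.

Suppose $A,B$ are nonempty and $\operatorname{dist}(A,B)>D$. The only possible splittings of $A\cup B$ into two sets of diameter at most $D$ are $(A,B)$ and $(B,A)$. So $\hat K^\circ-K^\circ-\Psi$ vanishes at $(A,B)$. Lemma 5 therefore bounds its norm by $C\eta$. ∎

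## 3. From local to global positivity

**Theorem 8.** For all $k,\Delta,R$ and $\varepsilon>0$ there is $\rho$ with the following property. Let $\tilde{\mathbb E}$ be an $R$-dependent functional of degree $2k$ on $U$ that is a pseudo-expectation on every ball of radius $\rho$. Then some degree-$2k$ pseudo-expectation on all of $U$ has every moment within $\varepsilon$ of the corresponding moment of $\tilde{\mathbb E}$.

*Proof.* Assume $\rho\ge R\ge1$. Every set with nonzero cumulant lies in a ball on which all moments are at most 1 in absolute value. So $|\kappa|$ and all moments are bounded in terms of $k,\Delta,R$.

Apply the noise of Lemma 4, changing moments by at most $\varepsilon/2$. We may then assume that $M\succeq cI$ on the subsets of each $\rho$-ball, with $0<c\le1$. By Lemma 6, $\|M\|\le\Lambda-2$ for some constant $\Lambda$. Neither $c$ nor $\Lambda$ depends on $\rho$.

We will choose $L$ large, then $\eta$ small, then $\rho$ large. The symbol $O(\eta)$ denotes a matrix of norm at most $C\eta$, where $C$ may depend on $L$.

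**Step 1: clusters.** For $1\le t\le L$, put $\ell_t=3^tR$. Call $A$ *$t$-good* if no distance between two of its points lies in $(\ell_t,3\ell_t]$. Subsets of $t$-good sets are $t$-good. Let $\Pi_t$ be the coordinate projection onto the $t$-good sets.

A $t$-good set splits uniquely into *clusters* of diameter at most $\ell_t$, at mutual distances greater than $3\ell_t$. Let $\mathcal C_t$ be the family of nonempty index sets of diameter at most $\ell_t$, and let $M_t$ be the restriction of $M$ to $\mathcal C_t$.

For a matrix $Y$ on $\mathcal C_t$, and $t$-good sets $A,B$ with clusters $A_i,B_j$, define
$$\operatorname{Per}(Y)(A,B)=\operatorname{perm}[Y(A_i,B_j)].$$
This is zero if the numbers of clusters differ. The matrix $\operatorname{Per}(Y)$ is a compression of $\bigoplus_{j\le k}Y^{\otimes j}$ to orthonormal symmetric tensors. So $Y\succeq cI$ implies $\operatorname{Per}(Y)\succeq c^k\Pi_t$.

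Since $\ell_t+2R\le3\ell_t$, each cluster of $B$ is within distance $R$ of at most one cluster of $A$, and vice versa. Using (1) and $Me_\emptyset=e_\emptyset$, we get
$$\Pi_tM\Pi_t=\operatorname{Per}(M_t).\tag{2}$$

**Step 2: the correction.** Let $\Psi_t=(cI-M_t)_+$, extended by zero outside $\mathcal C_t$. Then $M_t+\Psi_t\succeq cI$ on $\mathcal C_t$, and $\|\Psi_t\|\le\Lambda-1$.

Given $\delta>0$, choose a polynomial $g$ within $\delta$ of $u\mapsto(c-u)_+$ on $[-\Lambda,\Lambda]$. By (1), $M_t$ links only sets at distance at most $R$. So for large $\rho$ we have $g(M_t)(A,A)=g(M')(A,A)$, where $M'$ is the restriction of $M_t$ to the $\rho$-ball around a point of $A$. Since $M'\succeq cI$, we have $\|g(M')\|\le\delta$. It follows that $\Psi_t(A,A)\le2\delta$.

Put
$$Z=\sum_t\Psi_t,\qquad\Psi=\Lambda Z(I+Z)^{-1}.$$
The function $u/(1+u)$ is operator monotone, so
$$\Psi_t\preceq\Lambda\Psi_t(I+\Psi_t)^{-1}\preceq\Psi\preceq\Lambda Z,\qquad\|\Psi\|\le\Lambda.$$
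For a positive semidefinite matrix, a squared row norm is at most the operator norm times the diagonal entry. So the squared row norms of $\Psi$ and of each $\Psi_t$ are at most $2\Lambda^2L\delta$. Choose $\delta$ to make this at most $\eta^2$.

**Step 3: positivity on good sets.** We claim that
$$Y_t:=\Pi_t(M\odot\operatorname{Exp}\Psi_t)\Pi_t=\operatorname{Per}(M_t+\Psi_t)+O(\eta).\tag{3}$$

Write $M\odot\Psi_t^{\odot j}=J_j^\top(M\otimes\Psi_t^{\otimes j})J_j$, where $J_j$ sums over ordered splittings $(A^0,\dots,A^j)$. For $i\ge1$, let $E_i$ project onto the tuples in which $A^i\in\mathcal C_t$ is within distance $\ell_t$ of another coordinate.

When the other coordinates are fixed, only boundedly many $A^i$ qualify. Thus $E_i(I\otimes\cdots\otimes\Psi_t\otimes\cdots\otimes I)$, with $\Psi_t$ in position $i$, is block diagonal, and each block consists of boundedly many rows of $\Psi_t$. It is therefore $O(\eta)$.

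So, at a cost of $O(\eta)$, we may multiply $M\otimes\Psi_t^{\otimes j}$ on both sides by $\prod_i(I-E_i)$. For $t$-good $A$, this keeps just the splittings in which $A^1,\dots,A^j$ are whole clusters, and likewise for $B$. By (2), the surviving terms, summed with weights $1/j!$, are exactly the expansion of $\operatorname{Per}(M_t+\Psi_t)$. This proves (3).

For small $\eta$, we thus have $Y_t\succeq\frac12c^k\Pi_t$. Put $X=M\odot\operatorname{Exp}\Psi$. Subsets of good sets are good, and $\operatorname{Exp}(\Psi-\Psi_t)\succeq\mathbf 1$. Hence
$$\Pi_tX\Pi_t=\Pi_t\big(Y_t\odot\operatorname{Exp}(\Psi-\Psi_t)\big)\Pi_t\succeq Y_t\succeq\tfrac12c^k\Pi_t.$$

**Step 4: positivity everywhere.** We have $\|X\|\le\Lambda'$, where $\Lambda'$ depends on $k$ and $\Lambda$ but **not on $L$**. Each set fails to be $t$-good for at most $k^2$ values of $t$. So for any unit vector $f$, some $t$ has $\|f-\Pi_tf\|^2\le k^2/L$. Therefore
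$$\langle f,Xf\rangle\ge\tfrac12c^k(1-k^2/L)-2\Lambda'k/\sqrt L\ge\tfrac14c^k$$
if $L$ was chosen large enough.

Finally, apply Lemma 7 with $D=\ell_L$. The new functional has
$$\hat M=\operatorname{Exp}(K+\Psi+O(\eta))=X+O(\eta).$$
For small $\eta$ this is positive semidefinite, and the moments have changed by at most $\varepsilon/2$. Lemma 4 completes the proof. ∎

## 4. Proof of Theorem 1(a)

On $V(T)\times[m]$ and $V(G)\times[m]$ we use graph distance, with distinct bits at one vertex at distance 1. For $S\subset V(T)\times[m]$, let $\tau(S)$ be the number of edges in the subtree it spans.

**Lemma 9.** The following hold with $C=C(k,m,T)$.

1. At most $C(\tau+1)^Cq^\tau$ sets $S\ni u$ of size at most $2k$ have $\tau(S)=\tau$.
2. The matrix $1[\tau(A\cup B)=\tau]$, on nonempty sets of size at most $k$, has norm at most $C(\tau+1)^Cq^{\tau/2}$.

*Proof.* Root $T$, and let $T_A$ be the set of edges on paths from $A$ to the root. Fix $A$, and count the sets $B$ of size at most $2k$ with $\tau(A\cup B)=\tau$ and $|T_B\setminus T_A|=\beta$.

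Add the points of $B$ one at a time. Each new path branches off at an ancestor of an earlier point, within distance $\tau$ of that point. The new paths have total length $\beta$. So there are at most $C(\tau+1)^Cq^\beta$ such sets. Rooting at $u$ and taking $A=\{u\}$ gives part 1.

For part 2, use the Schur test with weights $w(A)=q^{-|T_A|/2}$. The symmetric difference of $T_A$ and $T_B$ lies in the subtree spanned by $A\cup B$. Hence $w(B)/w(A)\le q^{\tau/2-\beta}$. Multiply by the count and sum over $\beta\le\tau$. ∎

Edges can be indexed by their side-1 endpoint and an element of $[d_1]$, so part 2 also applies to matrices on $E(T)$. The nonzero entries of $(P_1P_2)^\ell$ equal $q^{-2\ell}$ and link edges at distance $2\ell$. Thus
$$\|(P_1P_2)^\ell\|_{\ell^2(E(T))}\le C(\ell+1)^Cq^{-\ell}.\tag{4}$$

**Lemma 10.** For a subcritical chain there is $\gamma<q^{-1/2}$ such that its output satisfies $|\kappa(S)|\le C\gamma^{\tau(S)}$ for $|S|\le2k$. Also, $|\operatorname{Cov}(f^e,f^{e'})|\le C_f\gamma^{\operatorname{dist}(e,e')}$ for each symmetric $f$.

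*Proof.* Choose $\gamma$ with $\mathrm{spr}(\hat P_1\hat P_2)<\gamma^2<1/q$. Consider the stars at the two ends of a path $s$. Their joint density, relative to the product of their marginals, is $1+\xi_s$, where $\xi_s$ has mean zero in each argument. It is the kernel of an alternating product of $|s|-1$ factors $\hat P_i$ on the finite-dimensional space $L_0^2(\pi)$. So $|\xi_s|\le C\gamma^{|s|}$. The covariance bound follows from the Markov property.

Cut the subtree spanned by $S$ into at most $4k$ paths, at its branch points and at the vertices of $S$. The stars at these vertices have joint density $\prod_s(1+\xi_s)$.

Replace each $\xi_s$ by $t_s\xi_s$. This gives a signed measure of mass 1, whose cumulant $\kappa(S)$ is a polynomial of bounded degree in the $t_s$. If some $t_s=0$, the measure factorises across $s$. Both sides contain points of $S$, so the cumulant vanishes. Every monomial therefore contains every $t_s$, and its coefficient is at most $C\prod_s\gamma^{|s|}$ in absolute value. ∎

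**Proposition 11.** Let $G_n$ be tree-like, and let $f$ be a polynomial of degree at most $2k$ in the variables $V(T)\times[m]$. Then $\liminf\mathrm{SoS}_{2k}(f_{G_n})\ge\tilde{\mathbb E}f$ in each of the following cases:

1. $\tilde{\mathbb E}$ is an $R$-dependent degree-$2k$ pseudo-expectation, invariant under $\mathrm{Aut}(T)$ and $\Sigma$;
2. $\tilde{\mathbb E}$ is the expectation of a subcritical chain.

*Proof.* For case 1, fix $\varepsilon$ and take $\rho\ge R$ from Theorem 8. Let $U$ consist of the bits at vertices of $G_n$ with acyclic $3\rho$-balls.

A covering map identifies the bits in such a ball, up to signs, with those in a ball of $T$. On a common subtree, two such identifications differ by an automorphism of $T$ and an element of $\Sigma$. So the cumulants of sets of diameter at most $R$ transfer unambiguously to $U$. Set all other cumulants of sets to zero.

On each $\rho$-ball, this functional is a restriction of $\tilde{\mathbb E}$ up to signs. Apply Theorem 8, and give the variables outside $U$ independent uniform values. The resulting value of $f_{G_n}$ is $\tilde{\mathbb E}f+O_f(\varepsilon)+o(1)$. Now let $\varepsilon\to0$.

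For case 2, first apply noise $\theta<1$, so that $M\succeq(1-\theta^2)^kI$. Then truncate the cumulants of sets:
$$\kappa_R(S)=\kappa(S)\,1[\tau(S)\le R].$$
By Lemmas 9 and 10, $|\kappa|$ and $\|K^\circ\|$ are finite. Moreover,
$$|\kappa-\kappa_R|+\|K^\circ-K_R^\circ\|\le C\sum_{\tau>R}(\tau+1)^C(\gamma\sqrt q)^\tau\longrightarrow0.$$
With Lemma 6, this gives $\|M-M_R\|\to0$, uniformly over finite sets of variables. So for large $R$ the truncation is a pseudo-expectation, and case 1 applies. Let $R\to\infty$ and then $\theta\to1$. ∎

*Proof of Theorem 1(a).* Fix a subcritical $\nu$, and a degree-$2k$ pseudo-expectation $\tilde{\mathbb E}_y$ optimal for $h_\nu$. The polynomial
$$f(z)=\tilde{\mathbb E}_y\,h(y\circ z)$$
has degree at most $2km$, and $\mathbb E_\nu f=\mathrm{SoS}_{2k}(h_\nu)$. Proposition 11 gives degree-$2km$ pseudo-expectations $\tilde{\mathbb E}_z$ on $G_n$ with $\tilde{\mathbb E}_zf_{G_n}\ge\mathbb E_\nu f-o(1)$.

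Substitute $x_v=y(z_v)$. Each resulting bit is $\pm1$-valued, of degree 1 in $y$ and at most $m$ in $z$. A tensor product of positive semidefinite moment matrices is positive semidefinite. So $\tilde{\mathbb E}_y\otimes\tilde{\mathbb E}_z$ induces a degree-$2k$ pseudo-expectation in $x$. Since $y$ is $\Sigma$-equivariant, its value on $h_{G_n}$ is $\tilde{\mathbb E}_zf_{G_n}$. Take the supremum over $\nu$. ∎

## 5. Proof of Theorem 1(b) and (c)

For a process $\mu$, put $\mathrm{ks}(\mu)=q\cdot\mathrm{spr}(P_1P_2\text{ on }\mathcal H_\mu)$. Let $T(a)$ be the subtree of vertices within distance $a$ of an endpoint of $e_0$.

The next proof combines neighbourhood types, as in [BCa], with Arveson's construction of quasicentral approximate units [Ar].

**Lemma 12.** Suppose $0<\delta\le1$ and $(1-\delta)^2\mathrm{ks}(\mu)<1$. For each $a$, some subcritical chain has output within total variation distance $\delta|E(T(a))|$ of $\mu$ on $T(a)$.

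*Proof.* Sample $z\sim\mu$. For an endpoint $v$ of $e$, let $t_j(e,v)$ be the isomorphism type of the $z$-coloured depth-$j$ subtree hanging from $v$ away from $e$.

Fix $L\ge a$. Independently for each edge $e=v_1v_2$, *erase* $e$ with probability $\delta$, setting $\omega_e=*$. Otherwise choose a level $j$ uniformly from $\{L+1,\dots,2L\}$ and set
$$\omega_e=(j,\ t_j(e,v_1),\ t_j(e,v_2)).$$
Let $\nu$ be the chain whose star laws are the laws of $(z_v,(\omega_e)_{e\ni v})$ in this experiment. The construction is $\Sigma$-equivariant, so the output of $\nu$ is $\Sigma$-invariant.

*Accuracy.* Under $\nu$, the levels and erasures are still independent. Condition on them, and suppose that no edge of $T(a)$ is erased. The types recorded at $e_0$ then have their $\mu$-law.

The type $t_i(e,v)$ consists of $z_v$ and the multiset of types $t_{i-1}(e',v')$ over the other edges $e'=vv'$. Every star of $\nu$ respects this relation among its recorded types. By induction from the leaves of $T(a)$, the depth-$a$ types recorded at $e_0$ are the true types of the output. Both laws are invariant under the stabiliser of $e_0$, so the total variation bound follows.

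*Subcriticality.* Let $\mathcal H_j\subset\mathcal H_\mu$ consist of the functions depending only on $T(j)$. Let $Q_j$ be the orthogonal projection onto it, and put $Q=\frac1L\sum_{j=L+1}^{2L}Q_j$.

Define $V:L_0^2(\pi)\to\mathcal H_\mu$ by $Vg=\mathbb E[g(\omega_{e_0})\mid z]$ in the original experiment. The edge states there are independent given $z$, so $\hat P_i=V^*P_iV$. Also $VV^*=(1-\delta)Q$. Hence
$$\mathrm{spr}(\hat P_1\hat P_2)=(1-\delta)^2\,\mathrm{spr}(QP_1QP_2).$$

Each $P_i$ is self-adjoint and maps $\mathcal H_j$ into $\mathcal H_{j+1}$. It is therefore block tridiagonal with respect to the spaces $\mathcal H_j\ominus\mathcal H_{j-1}$. On these spaces $Q$ is scalar, and consecutive scalars differ by at most $1/L$. Thus $\|QP_i-P_iQ\|\le2/L$, which gives
$$\|(QP_1QP_2)^\ell\|\le\|(P_1P_2)^\ell\|+8\ell^2/L.$$
Take $\ell$ large and then $L$ large. Gelfand's formula shows that $\nu$ is subcritical. ∎

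*Proof of (b).* Choose a $\Sigma$-equivariant injection $z:V(\tilde G)\to\{\pm1\}^m$, and let $\mu$ be the law of $z\circ\phi$. A symmetric function of $z\circ\phi$ depends only on $\phi(e_0)$. This embeds $\mathcal H_\mu$ isometrically in the mean-zero functions on $E(\tilde G)$, intertwining the $P_i$. So $\mathrm{ks}(\mu)\le\mathrm{ks}(G)$.

Take an optimal pseudo-expectation for $h_G$. View it as one on decoders, by setting $y(z_v)=x_v$ and fixing the unused table entries. Then $f(z')=\tilde{\mathbb E}h(y\circ z')$ satisfies $\mathbb E_\mu f=\mathrm{SoS}_{2k}(h_G)$, while $\mathbb E_\nu f\le s_k$ for every subcritical $\nu$.

The function $f$ is bounded by the sum of the absolute coefficients of $h$. It depends only on $T(a)$, for an $a$ determined by $h$. Lemma 12 applies with $\delta=1$, and with every $\delta\le1$ exceeding $(\mathrm{ks}(G)-1)_+$. It gives $\mathrm{SoS}_{2k}(h_G)\le s_k+C\delta$, which proves (b). ∎

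We use the following known theorem.

**Strong convergence** ([BC, OW]; see [MOSW, §2.3]). For every matrix polynomial $a$, the norm $\|a(\mathcal L_n)\|$ of a random signed lift converges in probability to the norm $\|a(\mathcal L_\infty)\|$ of the infinite lift. For unsigned lifts, the same holds on the orthogonal complement of the vectors constant on fibres.

*Proof of (c).* The deterministic statement follows from (a) and (b). The listed random graphs have a bounded expected number of cycles of each fixed length, so they are tree-like in probability. It remains to show $\mathrm{ks}\le1+o(1)$ in probability.

For uniform regular graphs, Friedman's theorem [Fr] bounds the nontrivial eigenvalues by $2\sqrt{d-1}+o(1)$ in absolute value. The Ihara–Bass formula then gives the claim.

In the other two models, $(P_1P_2)^\ell$ is a matrix polynomial in the lift. Decompose the functions on $E(\tilde G)$ into three invariant subspaces:

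- functions constant on fibres;
- the remaining functions that are even under $\Sigma$;
- in the signed case, the odd functions.

On the mean-zero part of the first subspace, the spectral radius is at most $1/q$. For lifts this is the hypothesis, and for matchings the radius is $1/(d-1)$. On the other two subspaces, strong convergence and (4) bound it by $(C(\ell+1)^C)^{1/\ell}/q+o(1)$ for every $\ell$. ∎

## 6. Proof of Theorem 1(d)

**Lemma 13.** The output of a subcritical chain is Ramanujan.

*Proof.* For symmetric $f$, the matrix $Y(e,e')=\operatorname{Cov}(f^e,f^{e'})$ is positive semidefinite and invariant. By Lemmas 9 and 10, it is bounded on $\ell^2(E(T))$. The mass-transport principle says that $\operatorname{tr}X:=X(e_0,e_0)$ is a trace on bounded invariant operators. Therefore
$$\operatorname{Var}(Ff)=\operatorname{tr}(FYF^\top)=\operatorname{tr}(Y^{1/2}F^\top FY^{1/2})\le\|F\|^2\operatorname{Var}f.\qquad∎$$

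Among probability measures on $(\{\pm1\}^r)^{V(T)}$, the Ramanujan processes are defined by linear invariance equations and by the inequalities
$$g_{F,f}(\mu):=\|F\|_{\ell^2(E(T))}^2\operatorname{Var}_\mu f-\operatorname{Var}_\mu(Ff)\ge0.\tag{5}$$
They form a compact set containing the uniform i.i.d. process. So $v=\max_\mu\mathbb E_\mu h$ is attained.

By (4), every Ramanujan process has $\mathrm{ks}\le1$. Lemma 12, with the identity decoder, gives
$$v\le\sup_\nu\max_yh_\nu(y)\le s_k.$$
The $s_k$ are nonincreasing. It remains to find, for each $\varepsilon>0$, a $k$ with $s_k\le v+\varepsilon$.

By compactness, finitely many of the defining constraints already force $\mathbb E_\mu h<v+\varepsilon$. These constraints and $h$ involve only the marginal of $\mu$ on a finite window. Regard that marginal as a vector of real variables, and add the constraints defining the probability simplex. Write all the constraints as $g_j\ge0$, with each equation written as two inequalities.

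Schmüdgen's theorem [Sc] states that a polynomial strictly positive on a compact set $\{g_j\ge0\ \forall j\}$ equals $\sum_I\sigma_I\prod_{j\in I}g_j$, where each $\sigma_I$ is a sum of squares. Apply it to $v+\varepsilon-\mathbb E_\mu h$.

Now let $\nu$ be any subcritical chain, and substitute for $\mu$ the law of $y\circ z$, with $z\sim\nu$. Each marginal probability becomes a polynomial in $y$, of degree at most the number of bits in the window. As functions of $y$, the constraints behave as follows.

- The equations hold identically.
- Each probability is an average of squared indicator functions, so it is a sum of squares.
- For (5), expand $f(y\circ z)=\sum_Sy^Sf_S(z)$. Each $f_S$ is symmetric. By Lemma 13, $g_{F,f}$ is a positive semidefinite quadratic form in the monomials $y^S$, so it is a sum of squares.

Thus $v+\varepsilon-h_\nu$ is a sum of squares of polynomials of degree at most some $k$ **independent of $\nu$**. Hence $s_k\le v+\varepsilon$. ∎

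## 7. Proof of Corollary 2

**Part 1.** By Theorem 1(b), every Ramanujan graph has SoS value at most $s_k$. A random $d$-regular graph is Ramanujan with probability bounded away from zero [HMY]. By Theorem 1(c), the supremum therefore equals $s_k$.

The multigraphs in [KY] may have half-loops. Their large random lifts have none, retain their cuts and independent sets, and have $\mathrm{ks}\le1+o(1)$ by strong convergence. So Theorem 1(b) gives $s_k\ge\gamma_d^{\rm MC}$.

For independent sets, put $\zeta_v=(1+x_v)/2$ and $\zeta'_v=\zeta_v\prod_{u\sim v}(1-\zeta_u)$. Apply Theorem 1 to $h=\zeta'_v$ at degree $2k(d+1)$. The $\zeta'_v$ are Boolean, and $\zeta'_u\zeta'_v=0$ holds identically on edges. So they inherit a feasible degree-$2k$ pseudo-expectation, of value at least $\gamma_d^{\rm IS}-o(1)$.

**Part 2.** The value of $s_1$ is from [MS]. Let $a$ be the least even integer with $a\ge d/2-\sqrt{d-1}$. As in [BBKMW], take two vertices with $a/2$ loops each, joined by $d-a$ edges. The second eigenvalue is $2a-d$, so this graph is Ramanujan. Its cut fraction $1-a/d$ gives the lower bound.

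If $d-1=b^2$ with $b$ odd, then $a=(b-1)^2/2$, and the cut fraction equals $s_1$.

Conversely, suppose $s_\infty=s_1$, and put $\lambda=2\sqrt{d-1}$. By Theorem 1(d), some Ramanujan process has $\mathbb E[x_v\sum_{u\sim v}x_u]=-\lambda$.

The operator $\Pi=(I+(d-1)P_1)/d$ projects onto functions of the side-1 endpoint, and $d\,\Pi P_2\Pi$ is the adjacency operator. Its norm on the tree is $\lambda$. Therefore
$$\mathbb E\Big[x_v\sum_{u\sim v}x_u\Big]\ge d(\mathbb Ex_v)^2-\lambda\operatorname{Var}x_v\ge-\lambda.$$
Equality forces $\mathbb Ex_v=0$ and $\sum_{u\sim v}x_u=-\lambda x_v$ almost surely. So $\lambda$ is an integer congruent to $d$ modulo 2. Then $d-1$ is a square and $d$ is even.

**Part 3.** Take one variable and four copies of the clause $\mathrm{NAE}(x,x,\bar x)$. This instance has value 1, and $q=\sqrt{22}$.

On mean-zero functions on $E(\tilde G)$, the operator $P_1$ fixes the unit vector $u$ that records the sign of the literal. It equals $-1/11$ on $u^\perp$. The operator $P_2$ has eigenvalues $1$ and $-1/2$, and $\langle u,P_2u\rangle=-1/3$.

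The plane spanned by $u$ and $P_2u$ is invariant under both operators. On it, $P_1P_2$ has determinant $1/22$ and trace $-\frac13-\frac1{11}\cdot\frac56=-\frac9{22}$. Its eigenvalues are non-real, of modulus $1/\sqrt{22}$. On the orthogonal complement, its norm is at most $1/11$. So $\mathrm{ks}=1$. Theorem 1(b) gives $s_k\ge1$, and Theorem 1(a) finishes the proof. ∎

## 8. Proof of Theorem 3

For $j\in[n]$, define $x^{(j)}_g=\sigma x_{j'}$ when $\mathcal L_n^ge_j=\sigma e_{j'}$. Then $x^\top A_nx/(nr)$ is the average of $h_p(x^{(j)})$ over $j$.

With high probability, for all but $o(n)$ indices $j$, this identifies a ball of any fixed radius in the lift with a ball in the Cayley tree of $\Gamma$. Moving the base point changes the identification by a right translation and a global sign. So the proof of case 1 of Proposition 11 applies to any admissible pseudo-expectation. This proves (b).

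**Lower bound in (a).** Start with a $t$-consistent admissible pseudo-expectation, and take $\rho\ge tR$ in that proof. Any $t$ variables split into groups of diameter at most $tR$, at mutual distance greater than $R$. Before Theorem 8 is applied, their correlation matrix is block diagonal, with blocks in the cut polytope. So it lies in the cut polytope.

Theorem 8 moves each entry by at most $\varepsilon$. The identity is an interior point of the cut polytope, so mixing in an $O_t(\varepsilon)$ multiple of it restores $t$-consistency.

**Upper bound in (a).** By passing to subsequences, we may assume that strong convergence holds almost surely for all scalar polynomials. Take optimal solutions $\tilde{\mathbb E}_n$. Along a subsequence attaining the limit superior of the values, let $X$ be a pointwise limit of
$$X_n(g,g')=\frac1n\sum_j\tilde{\mathbb E}_n\big[x^{(j)}_g(x^{(j)}_{g'})^\top\big].$$
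This kernel is right-invariant, positive semidefinite and $t$-consistent. Its value on $h_p$ is that limit superior.

For a scalar polynomial $a$, Cauchy–Schwarz and strong convergence give
$$\Big|\sum_ga_gX(g,1)_{ii'}\Big|\le\|a(\mathcal L_\infty)\|.$$
Haagerup's inequality for virtually free groups [Ha, Jo] states that $\|a(\mathcal L_\infty)\|\le C(\ell+1)^C\|a\|_2$ when $a$ is supported on words of length $\ell$.

Take $a_g=X(g,1)_{ii'}1[|g|=\ell]$. The two inequalities give $\|a\|_2\le C(\ell+1)^C$. A second use of Haagerup's inequality shows that the part of $X$ at distance $\ell$ has operator norm at most polynomial in $\ell$.

For $\theta<1$, multiply $X(g,g')$ by $\theta^{\operatorname{dist}(g,g')}$. This factor is the correlation of a $\pm1$ Markov chain on the tree, so positivity and $t$-consistency are preserved.

Truncating the result at distance $R$ changes it by $o_R(1)$ in operator norm, and hence in every entry. Mixing in $o_R(1)$ of the identity restores both properties. With first moments zero, this is an admissible $t$-consistent pseudo-expectation. Let $R\to\infty$ and then $\theta\to1$. ∎
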